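\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\id{\operatorname{id}}
\def\Diff{\operatorname{Diff}}
\def\Gev{\operatorname{Gev}}
\def\Homeo{\operatorname{Homeo}}
\def\dist{\operatorname{dist}}
\begin{document}
\title[Local subgroups and regularity]{Local subgroups and the regularity of group actions on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated group which acts faithfully by $C^r$ diffeomorphisms on every manifold for every finite $r$, but has no faithful $C^\infty$ action on any compact manifold. Thus finitely generated subgroups distinguish finite from infinite differentiability in every dimension. We also show that the finitely generated subgroups of the Gevrey diffeomorphism groups of a closed manifold determine the Gevrey exponent.
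\end{abstract}

\maketitle

\section{Introduction}

A group of homeomorphisms with many elements of small support remembers the space on which it acts. This principle goes back to Dye's work on measure preserving transformations (\cite{Dye}), and was developed by Rubin (\cite{Ru}) and by Giordano--Putnam--Skau (\cite{GPS}). Matsumoto established it for the continuous full groups of one-sided topological Markov shifts (\cite{Ma}). His proof rests on the local subgroups $\Gamma_O$, consisting of the elements supported in an open set $O$. An element is the identity on $O$ exactly when it commutes with $\Gamma_O$, so that supports are recorded in commutation relations.

Let $\Diff^r(M)$ be the group of $C^r$ diffeomorphisms of a manifold $M$. By a theorem of Filipkiewicz, this abstract group determines both $M$ and $r$ (\cite{Fi}; see \cite{Hu} for homomorphisms between such groups). The \emph{critical regularity problem} asks whether $r$ is already visible in the finitely generated subgroups. For the circle and the compact interval it was solved by Kim--Koberda, who found for each real $r\ge1$ a finitely generated subgroup of $\Diff^r(M)$ that embeds in no $\Diff^s(M)$ with $s>r$ (\cite{KK}, cf. \cite{KK2}). Mann--Wolff gave another approach, by recovering a map from a group that contains it (\cite{MW}). Both approaches depend on one-dimensional dynamics. In higher dimensions, Thurston's stability theorem separates $C^0$ from $C^1$ (\cite{Th}), while the theorems of Brown--Fisher--Hurtado on lattices bound the dimension rather than the regularity (\cite{BFH}). To our knowledge, the following two questions have remained open.
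\begin{enumerate}
\item[(a)] Let $M$ be a compact manifold with $\dim M\ge2$, and let $2\le r<\infty$. Does $\Diff^r(M)$ have a finitely generated subgroup which does not embed in $\Diff^\infty(M)$?
\item[(b)] If a finitely generated group embeds in $\Diff^r(M)$ for all finite $r$, does it embed in $\Diff^\infty(M)$?
\end{enumerate}
Question (b) is not covered by the results above even in dimension one.

In this paper we answer both questions for all compact manifolds. The subscript $c$ indicates compact support.

\begin{thm}\label{thm:A}
There are continuum many pairwise nonisomorphic finitely generated torsion-free groups $G$ with the following two properties:
\begin{enumerate}
\item[(i)] $G$ embeds in $\Diff^r_c(M)$ for every finite $r$ and every manifold $M$ of positive dimension.
\item[(ii)] $G$ does not embed in $\Diff^\infty(N)$ for any compact manifold $N$.
\end{enumerate}
\end{thm}

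So the answer to (a) is yes and the answer to (b) is no. There is no restriction on the dimension of $N$. If the group may depend on $r$, all nontrivial smooth actions can be excluded.

\begin{cor}\label{cor:B}
For every finite $r$, the group $\Diff^r(S^1)$ contains an infinite finitely generated simple group all of whose $C^\infty$ actions on compact manifolds are trivial.
\end{cor}

Between the analytic and the smooth diffeomorphisms lie the groups $\Gev^\alpha(M)$ of diffeomorphisms of Gevrey class $\alpha$. On this scale we solve the critical regularity problem in every dimension.

\begin{thm}\label{thm:C}
Let $\alpha>1$ and $n\ge1$. There is a finitely generated subgroup of $\Gev^\alpha_c(\R^n)$ which does not embed in $\Gev^\beta(N)$ for any $\beta\ge1$ and any closed real analytic manifold $N$ with $\beta\dim N<\alpha n$.
\end{thm}

\begin{cor}\label{cor:D}
Let $M$ be a closed real analytic manifold and $\alpha>1$. Then $\Gev^\alpha(M)$ has a finitely generated subgroup which embeds neither in $\Gev^\beta(M)$ for any $1\le\beta<\alpha$, nor in $\Gev^\alpha(N)$ for any closed real analytic $N$ with $\dim N<\dim M$.
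\end{cor}

We do not separate two finite regularities $r<s$ in dimension at least two. That part of the problem is left open.

Our strategy is to keep track of word lengths in the reconstruction by local subgroups. The support of an element can be tested on $2^k$ disjoint intervals by commutators of length $O(k)$. These commutators are relations of the abstract group, so every faithful action has to reproduce all the answers. For an action by Lipschitz maps, the answers are determined by the generators up to an error $\Lambda^{-O(k)}$. At that precision a $C^\infty$ map carries far fewer than $2^k$ bits. Comparing classes of functions by their metric entropy is an idea of Vitushkin and of Kolmogorov--Tikhomirov (\cite{Vi}, \cite{KT}). Storing a sequence in one element of a wreath product and extracting it by commutators goes back to B.~H.~Neumann and H.~Neumann (\cite{NN}). Infinite products of small diffeomorphisms with disjoint supports also play a central role in \cite{KK}.

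The paper is arranged as follows. Section 2 fixes notation and collects facts on local subgroups. Section 3 introduces coded families of groups and shows that almost no member of a large coded family acts faithfully and smoothly. Section 4 constructs the groups of Theorem \ref{thm:A}. Section 5 reconstructs a map from short words and applies this to Gevrey maps. The main results are deduced in Section 6.

\section{The diffeomorphism groups and the local subgroups}

Manifolds are smooth and of positive dimension. Compact manifolds may have boundary, and closed manifolds have none. The letters $r,s$ denote positive integers from now on. Euclidean spaces carry the maximum norm, and $[g,h]=ghg^{-1}h^{-1}$. We use the notation of \cite[Section 2]{Ma}.

\medskip\noindent
{\bf Definition.} For an open set $O\subset M$, the \emph{local subgroup} of $O$ is
\[
\Gamma_O=\{\gamma\in\Homeo(M)\mid \gamma(x)=x\text{ for all }x\notin O\}.
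\]

We have $g\Gamma_Og^{-1}=\Gamma_{g(O)}$, and local subgroups of disjoint sets commute. The next lemma is the classical double commutator argument.

\begin{lem}[cf. \cite{Hi}, {\cite[Sections 2 and 3]{Ma}}]\label{lem:comm}
Let $a,b\in\Gamma_O$ and $g\in\Homeo(M)$.
\begin{enumerate}
\item[(i)] If $g|_O=\id$, then $[[g,a],b]=\id$.
\item[(ii)] If $g(O)\cap O=\emptyset$, then $[[g,a],b]=[a^{-1},b]$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (i) we have $gag^{-1}=a$. In case (ii) the first factor of $[g,a]=(gag^{-1})a^{-1}$ lies in $\Gamma_{g(O)}$, so it commutes with $a$ and $b$.
\end{proof}

\begin{lem}\label{lem:radial}
The group $\Diff^r_c(\R)$ embeds in $\Diff^r_c(M)$ for every manifold $M$.
\end{lem}
\begin{proof}
Put $n=\dim M$. The interior of $M$ has an open subset diffeomorphic to $S^{n-1}\times\R$. Let $g$ act there by $\id\times g$, and trivially elsewhere.
\end{proof}

The flattening in the following lemma is a well-known device (cf. \cite{Ts}).

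\begin{lem}\label{lem:aff}
Let $J\subset\R$ be a compact interval with nonempty interior. The group of maps $x\mapsto\mu x+\tau$, where $\mu>0$ and $\tau\in\R$, embeds in $\Diff^\infty_c(\R)\cap\Gamma_{J^\circ}$ in such a way that the translations form the flow of a smooth vector field.
\end{lem}
\begin{proof}
We may take $J=[-\pi/2,\pi/2]$. Put $\sigma=\tan y$ and $\psi(y)=\sinh(\sinh\sigma)$. The diffeomorphism $\psi:J^\circ\to\R$ pulls the vector fields $\partial_x$ and $x\partial_x$ back to
\[
\frac{1}{\cosh(\sinh\sigma)\cosh\sigma\,(1+\sigma^2)}\,\partial_y,
\qquad
\frac{\tanh(\sinh\sigma)}{\cosh\sigma\,(1+\sigma^2)}\,\partial_y .
\]
Every $\sigma$-derivative of either coefficient is $O(e^{-|\sigma|})$. Since $d/dy=(1+\sigma^2)\,d/d\sigma$, all $y$-derivatives tend to zero at the ends of $J$. So both fields extend by zero to smooth fields on $\R$, and their flows generate the required group.
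\end{proof}

Let $\alpha\ge1$. A smooth map between open subsets of Euclidean spaces is of \emph{Gevrey class $\alpha$} if, on each compact set, its partial derivatives of order $s$ are bounded by $B^{s+1}s!^\alpha$, with $B$ independent of $s$. Class $1$ consists of the analytic maps. Each class is closed under products, composition and inversion of diffeomorphisms (\cite{Ko}), and for $\alpha>1$ it contains cut-off functions. Hence the groups $\Gev^\alpha(M)$ and $\Gev^\alpha_c(M)$ are defined for every real analytic manifold $M$.

There are countably many compact manifolds up to diffeomorphism. A closed real analytic manifold embeds analytically in a Euclidean space (\cite{Gr}), and its analytic structure is determined up to isomorphism by its smooth structure. We fix one manifold $N$ of each type and write $d=\dim N$. We also fix an embedding $N\subset\R^q$ and smooth maps $\phi_1,\dots,\phi_\nu:[0,1]^d\to N$ whose images cover $N$. When $N$ is closed, all these data are chosen analytic.

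For maps $g,g':N\to N$ put
\[
\dist(g,g')=\sup_{x\in N}|g(x)-g'(x)|.
\]
If $g$ is smooth, then it is Lipschitz for the metric of $\R^q$. We denote by $\|g\|_s$ the largest absolute value of a partial derivative of order at most $s$ of a coordinate of one of the maps $g\circ\phi_j$. If $g\in\Gev^\beta(N)$, there is an integer $B\ge1$ with $\|g\|_s\le B^{s+1}s!^\beta$ for all $s$.

\section{Coded families}

The aim of this section is Proposition \ref{prop:count}, which is our obstruction to smooth actions. Let $F$ be the free group on a finite set $\Sigma$. The elements of $\Sigma\cup\Sigma^{-1}$ are called letters, and $|W|$ is the length of $W\in F$.

\begin{lem}\label{lem:words}
Let $\rho,\rho':F\to\Homeo(N)$ be homomorphisms, and let $\Lambda\ge2$. Suppose that $\rho(\sigma)$ is $\Lambda$-Lipschitz and $\dist(\rho(\sigma),\rho'(\sigma))\le\delta$ for each letter $\sigma$. Then
\[
\dist(\rho(W),\rho'(W))\le(\Lambda^{|W|}-1)\,\delta\qquad\text{for all }W\in F.
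\]
\end{lem}
\begin{proof}
For a letter $\sigma$ we have
\[
\dist(\rho(\sigma W),\rho'(\sigma W))\le\Lambda\dist(\rho(W),\rho'(W))+\delta .
\]
Since $\Lambda(\Lambda^l-1)+1\le\Lambda^{l+1}-1$, the assertion follows by induction.
\end{proof}

We need a standard entropy estimate with explicit dependence on $s$.

\begin{lem}[cf. \cite{KT}]\label{lem:entropy}
Let $K\ge1$ and $0<\delta<1$, and let $s,m$ be positive integers such that
\begin{equation}\label{eqn:taylor}
\frac{K}{s!}\Big(\frac dm\Big)^s\le\frac\delta8 .
\end{equation}
Then the smooth maps $g:N\to N$ with $\|g\|_s\le K$ can be divided into at most
\begin{equation}\label{eqn:classes}
(9Ks^d/\delta)^{\nu q(ms)^d}
\end{equation}
classes, so that $\dist(g,g')\le\delta$ whenever $g$ and $g'$ are in the same class.
\end{lem}
\begin{proof}
Cut $[0,1]^d$ into $m^d$ equal cubes. On each cube, expand each coordinate of each $g\circ\phi_j$ to order $s-1$ at a fixed vertex. By \eqref{eqn:taylor} the remainder is at most $\delta/8$. Each Taylor polynomial has at most $s^d$ coefficients, all in $[-K,K]$.

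Cut $[-K,K]$ into at most $9Ks^d/\delta$ intervals of length at most $\delta/(4s^d)$. Put $g$ and $g'$ in the same class if corresponding coefficients always lie in the same interval. The number of classes is at most \eqref{eqn:classes}. Two maps in one class differ by at most $\delta/4+2\cdot\delta/8$.
\end{proof}

Let $P_1,P_2,\dots$ be nonempty finite sets. Give $P=\prod_kP_k$ the product of the uniform probability measures. Fix $z\in F$ and positive integers $\ell_k\to\infty$.

\medskip\noindent
{\bf Definition.} A family $(G_p)_{p\in P}$ of quotients of $F$ is \emph{coded}, with marker $z$ and lengths $\ell_k$, if the following holds. Whenever $p$ and $p'$ differ in one of the first $k$ coordinates, there is $W\in F$ with $|W|\le\ell_k$ such that $W=z$ in one of the groups $G_p,G_{p'}$ and $W=1$ in the other.

\begin{prop}\label{prop:count}
Let $(G_p)_{p\in P}$ be a coded family, and let $c,\kappa>0$.
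\begin{enumerate}
\item[(i)] Suppose that $\log|P_k|\ge e^{c\ell_k}$ for all large $k$. Then for almost every $p$, every homomorphism $G_p\to\Diff^\infty(N)$, with $N$ any compact manifold, sends $z$ to the identity.
\item[(ii)] Suppose that $\log|P_k|\ge c\,\ell_k^{\kappa+1}$ for all large $k$. Then for almost every $p$, every homomorphism $G_p\to\Gev^\beta(N)$, with $N$ closed, $\beta\ge1$ and $\beta\dim N<\kappa$, sends $z$ to the identity.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $N$, an integer $\Lambda\ge2$ and a set $\mathcal B\subset\Diff^\infty(N)$. Let $E(N,\Lambda,\mathcal B)$ be the set of those $p$ for which there is a homomorphism $\rho_p:G_p\to\Diff^\infty(N)$ such that
\[
\dist(\rho_p(z),\id)\ge1/\Lambda
\]
and $\rho_p(\sigma)$ is a $\Lambda$-Lipschitz element of $\mathcal B$ for every letter $\sigma$. Choose one $\rho_p$ for each such $p$.

Put $\delta_k=\Lambda^{-\ell_k-1}$. Suppose that $\mathcal B$ is divided into $C_k$ classes of diameter at most $\delta_k$. Let $p,p'\in E(N,\Lambda,\mathcal B)$ be such that $\rho_p(\sigma)$ and $\rho_{p'}(\sigma)$ lie in the same class for every letter $\sigma$. By Lemma \ref{lem:words},
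\[
\dist(\rho_p(W),\rho_{p'}(W))<1/\Lambda\qquad\text{whenever }|W|\le\ell_k .
\]
So no such $W$ equals $z$ in one group and $1$ in the other. Hence $p$ and $p'$ agree in the first $k$ coordinates. It follows that $E(N,\Lambda,\mathcal B)$ is covered by $C_k^{2|\Sigma|}$ cylinder sets, each of measure at most $1/|P_k|$. Therefore it is a null set as soon as
\begin{equation}\label{eqn:null}
\log C_k=o(\log|P_k|).
\end{equation}

(i) Given $N$ and $\Lambda$, fix $s=s(N,\Lambda)$ so large that $(d/s)\log\Lambda<c$. For an integer $K\ge1$ let $\mathcal B=\{g\mid\|g\|_s\le K\}$. Condition \eqref{eqn:taylor} holds for $\delta=\delta_k$ and $m=\lceil d(8K/\delta_k)^{1/s}\rceil$. Lemma \ref{lem:entropy} then gives
\[
\log C_k=O\big(\ell_k\Lambda^{\ell_kd/s}\big)=o(e^{c\ell_k}),
\]
so \eqref{eqn:null} holds.

Suppose that $G_p$ has a smooth action on $N$ in which $z$ acts nontrivially. Choose $\Lambda$ large enough for the Lipschitz and displacement conditions. This determines $s$. Since the action is $C^\infty$, we can then choose $K$ bounding $\|\cdot\|_s$ on the letters. Thus $p$ lies in one of countably many null sets, indexed by $(N,\Lambda,K)$.

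(ii) Increasing $\beta$ slightly, we may assume that it is rational. For an integer $B\ge1$ let
\[
\mathcal B=\{g\mid\|g\|_s\le B^{s+1}s!^\beta\text{ for all }s\}.
\]
We apply Lemma \ref{lem:entropy} with $\delta=\delta_k$ and
\[
s=\lceil\log(8B/\delta_k)\rceil,\qquad K=B^{s+1}s!^\beta,\qquad m=\lceil3Bds^{\beta-1}\rceil .
\]
The left side of \eqref{eqn:taylor} is at most $B(Bds^{\beta-1}/m)^s\le B3^{-s}\le\delta_k/8$. We have $s=O(\ell_k)$, $ms=O(\ell_k^\beta)$ and $\log(9Ks^d/\delta_k)=O(\ell_k\log\ell_k)$. Hence
\[
\log C_k=O\big(\ell_k^{\beta d+1}\log\ell_k\big),
\]
and \eqref{eqn:null} holds because $\beta d<\kappa$. We conclude as in (i), since there are countably many choices of $(N,\Lambda,\beta,B)$.
\end{proof}

\section{Actions of every finite regularity}

In this section we attach a group $G_S$ to each set $S$ of binary words. We show that short commutators in $G_S$ detect $S$, and that $G_S$ embeds in $\Diff^r_c(\R)$ for all $r$.

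Let $\Omega$ be the set of finite words over $\{0,1\}$, including the empty word. Put $\varphi_0(x)=x/3$ and $\varphi_1(x)=(x+2)/3$. For $w=w_1\cdots w_k$ put $\varphi_w=\varphi_{w_1}\circ\cdots\circ\varphi_{w_k}$, and set
\[
I_w=\varphi_w([0,1]),\qquad J=[4/9,5/9],\qquad J_w=\varphi_w(J).
\]
The intervals $I_w$ correspond to the cylinder sets of the one-sided full $2$-shift. The interval $J_w$ lies in the gap between $I_{w0}$ and $I_{w1}$, so the $J_w$ are pairwise disjoint. We single out the word $o=01$.

\begin{lem}\label{lem:H}
There are $h_0,h_1\in\Diff^\infty_c(\R)$ which permute the intervals $J_w$, $w\in\Omega$, are affine on each of them, and satisfy $h_i(J_{ov})=J_{oiv}$ for all $v\in\Omega$.
\end{lem}
\begin{proof}
We use the following two tables $(v_1,\dots,v_4)\to(v'_1,\dots,v'_4)$:
\[
h_0:(00,01,10,11)\to(00,010,011,1),\qquad
h_1:(000,001,01,1)\to(00,010,011,1).
\]
On $I_{v_j}$ define the map to be $\varphi_{v'_j}\varphi_{v_j}^{-1}$. It sends $J_{v_jv}$ affinely onto $J_{v'_jv}$ for every $v$.

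Exactly three of the intervals $J_w$ are not contained in any $I_{v_j}$, one between each two consecutive $I_{v_j}$. The same holds for the $I_{v'_j}$. Match these three intervals in order, by increasing affine maps.

We have now prescribed increasing affine maps on seven disjoint compact intervals, whose images are disjoint and in the same order. Such a map extends to an element of $\Diff^\infty_c(\R)$. The last assertion holds because the table of $h_i$ sends $01$ to $01i$.
\end{proof}

Fix $h_0,h_1$, and let $H$ be the group of diffeomorphisms they generate. It acts on $\Omega$ by $h(J_w)=J_{h(w)}$. There is only one increasing affine map from $J$ onto $J_{h(w)}$, so
\begin{equation}\label{eqn:charts}
h\circ\varphi_w=\varphi_{h(w)}\quad\text{on }J.
\end{equation}
For $v=v_1\cdots v_k\in\Omega$ put $u_v=h_{v_1}\cdots h_{v_k}$. Then $u_v(o)=ov$.

Let $L=\Z\wr\Z$, with standard generators $a$ and $t$. For every transcendental $\mu>0$, the assignment
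\begin{equation}\label{eqn:L}
a:x\mapsto x+1,\qquad t:x\mapsto\mu x
\end{equation}
is a faithful affine action of $L$, in which $t^{-k}at^k$ is the translation by $\mu^{-k}$. We form the unrestricted wreath product $L^\Omega\rtimes H$, where $(hgh^{-1})_{h(w)}=g_w$. We identify $L$ with the coordinate subgroup at $o$.

\medskip\noindent
{\bf Definition.} Let $S$ be a set of nonempty words. Let $f_S\in L^\Omega$ have coordinate $t^{-|v|}at^{|v|}$ at $ov$ for each $v\in S$, and coordinate $1$ elsewhere. We put
\[
G_S=\langle h_0,h_1,a,t,f_S\rangle\subset L^\Omega\rtimes H .
\]

This definition involves neither $r$ nor $\mu$. We regard $G_S$ as a quotient of the free group on $\{h_0,h_1,a,t,f\}$, by sending $f$ to $f_S$. For a word $v$ of length $k\ge1$ we set
\[
z=[a,t],\qquad W_v=t^k\,[u_v^{-1}fu_v,\,t]\,t^{-k}.
\]
Then $|W_v|\le6k+4\le10k$.

\begin{lem}\label{lem:relations}
In $G_S$ we have $z\ne1$ and
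\begin{equation}\label{eqn:relations}
W_v=z\quad\text{for }v\in S,\qquad W_v=1\quad\text{for }v\notin S .
\end{equation}
\end{lem}
\begin{proof}
The elements $a$ and $t$ do not commute in $L$, so $z\ne1$. The coordinate of $u_v^{-1}f_Su_v\in L^\Omega$ at $o$ is the coordinate of $f_S$ at $ov$. As $t$ is trivial in every other coordinate, $[u_v^{-1}f_Su_v,t]$ equals $[t^{-k}at^k,t]=t^{-k}zt^k$ if $v\in S$, and equals $1$ otherwise.
\end{proof}

\begin{prop}\label{prop:embed}
For every $S$ and every finite $r$, the group $G_S$ embeds in $\Diff^r_c(\R)$.
\end{prop}
\begin{proof}
Choose a transcendental number $\mu>3^r$. By \eqref{eqn:L} and Lemma \ref{lem:aff}, there is an embedding $\lambda:L\to\Diff^\infty_c(\R)\cap\Gamma_{J^\circ}$ such that $\lambda(t^{-k}at^k)$ is the time $\mu^{-k}$ map of a fixed smooth compactly supported vector field. Hence there is a constant $C$ with
\begin{equation}\label{eqn:small}
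\|\lambda(t^{-k}at^k)-\id\|_{C^r}\le C\mu^{-k}\qquad\text{for all }k\ge0 .
\end{equation}

For $g\in L^\Omega$ let $\rho(g)$ be $\varphi_w\lambda(g_w)\varphi_w^{-1}$ on each $J_w$, and the identity elsewhere. This is an increasing bijection of $\R$, hence a homeomorphism. By \eqref{eqn:charts}, the formula $\rho(gh)=\rho(g)\circ h$ defines a homomorphism $\rho:L^\Omega\rtimes H\to\Homeo(\R)$.

We check that $\rho$ is injective. Suppose $\rho(g)\circ h=\id$. Then $h$ preserves each $J_w$, so it is the identity on each $J_w$ by \eqref{eqn:charts}. Thus $\lambda(g_w)=\id$ for all $w$. This gives $g=1$, and then $h=\id$.

The images of $h_0,h_1,a,t$ are smooth and compactly supported, so it remains to examine $\rho(f_S)$. We have
\[
\rho(f_S)-\id=\sum_{v\in S}\eta_v,
\]
where $\eta_v$ is smooth and supported in $J_{ov}$. The map $\varphi_{ov}$ has slope $3^{-|v|-2}$. So \eqref{eqn:small} gives
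\[
\|\eta_v\|_{C^r}\le C\,3^{(|v|+2)r}\mu^{-|v|},
\]
which tends to zero as $|v|\to\infty$. The supports of the $\eta_v$ are disjoint, so the partial sums over $|v|\le k$ converge in the $C^r$ norm. Thus $\rho(f_S)$ is of class $C^r$. Its derivative is positive on each $J_{ov}$ and equals $1$ elsewhere. Therefore $\rho(f_S)\in\Diff^r_c(\R)$.
\end{proof}

\section{Reconstruction of a map from short words}

For Gevrey maps we need to recover the values of a map, and not only its support. This is done in Lemma \ref{lem:reconstruct}, which is a quantitative form of reconstruction by local subgroups. We then produce a coded family in $\Gev^\alpha_c(\R^n)$. The notation of Section 4 is not used in this section.

Fix $\alpha>1$ and $n\ge1$. Put $Q=[0,1]^n$ and $O=(1/4,1/2)^n$, and let $e_1$ be the first basis vector. Take a cut-off function $\chi$ of class $\alpha$, compactly supported in $Q^\circ$ and equal to $1$ on $[1/4,3/4]^n$. We fix the following elements of $\Gev^\alpha_c(\R^n)$.
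\begin{enumerate}
\item For each $\omega\in\{0,1\}^n$, a map $h_\omega$ with $h_\omega(x)=(x+\omega)/2$ on $Q$. One may take the $m$-th iterate of $x\mapsto x+(1-2^{-1/m})\chi_0(x)(\omega-x)$, where $m$ is large and $\chi_0$ is a cut-off function of class $\alpha$ equal to $1$ on $Q$.
\item A map $b\in\Gamma_{Q^\circ}$ with $b(O)\cap O=\emptyset$. One may take the $m$-th iterate of $x\mapsto x+\chi(x)e_1/(4m)$ for large $m$.
\item A map $a\in\Gamma_O$ with $a\ne\id$.
\end{enumerate}
Put $z=[a^{-1},b]$. It is not the identity, since $bab^{-1}\in\Gamma_{b(O)}$.

A \emph{dyadic cube of level $l$} is one of the closed cubes of side $2^{-l}$ in the standard subdivision of $Q$. For such a cube $D$ there is a word $u_D$ of length $l$ in the $h_\omega$ which maps $Q$ onto $D$ by a homothety. Let $F$ be the free group on the symbols $h_\omega,a,b$ and one more symbol $f$. For $W\in F$ and $g\in\Homeo(\R^n)$, let $W(g)$ be the homeomorphism obtained by substituting $g$ for $f$.

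\begin{lem}\label{lem:reconstruct}
Let $g,g'\in\Gamma_{Q^\circ}$, and suppose that $g$, $g^{-1}$ and $g'$ are $2$-Lipschitz. Let $L\ge1$ be an integer, and suppose that $|g(x)-g'(x)|\ge2^{-L}$ for some $x\in Q$. Then there is $W\in F$ such that
\[
|W|\le16L+106,\qquad W(g)=z,\qquad W(g')=\id .
\]
\end{lem}
\begin{proof}
Put $l=L+3$, and let $D$ be a dyadic cube of level $l$ containing $x$. The sets $g(D)$ and $g'(D)$ lie within $2^{-L-2}$ of $g(x)$ and $g'(x)$ respectively, so they are disjoint.

The set $u_D(O)$ is an open ball of radius $2^{-l-3}$. Let $y$ be its centre. Since $g^{-1}$ is $2$-Lipschitz, $gu_D(O)$ contains the open ball of radius $2^{-l-4}$ about $g(y)\in Q$. Hence it contains a dyadic cube $D'$ of level $l+5$. Put
\[
V=u_{D'}^{-1}\,f\,u_D\,b\,u_D^{-1}\,f^{-1}\,u_{D'},\qquad W=[[V,a],b].
\]
Then $|V|\le4l+13$, and so $|W|\le16l+58=16L+106$.

The map $u_D^{-1}g^{-1}u_{D'}$ sends $Q^\circ$ into $O$, and $b$ moves $O$ off itself. Hence $V(g)$ moves $Q^\circ$ off itself, and Lemma \ref{lem:comm} (ii) gives $W(g)=z$.

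On the other hand, $g'u_Dbu_D^{-1}g'^{-1}$ is supported in $g'(D)$, which is disjoint from $D'\subset g(D)$. Hence $V(g')$ is the identity on $Q^\circ$, and Lemma \ref{lem:comm} (i) gives $W(g')=\id$.
\end{proof}

\begin{prop}\label{prop:gevrey}
There is a coded family $(G_p)_{p\in P}$ of subgroups of $\Gev^\alpha_c(\R^n)$, with marker $z\ne\id$, such that $\log|P_k|\ge c\,\ell_k^{\alpha n+1}$ for some $c>0$ and all $k$.
\end{prop}
\begin{proof}
Let $L_1<L_2<\cdots$ be positive integers, to be specified below. Put
\[
m_k=\lfloor L_k^\alpha\rfloor,\qquad \Xi_k=\{1,\dots,m_k\}^n,\qquad P_k=\{0,1,\dots,2^{L_k}-1\}^{\Xi_k}.
\]
For $p=(p_k)\in P$ define
\[
\theta_{p,k}(x)=2^{-2L_k}\sum_{\xi\in\Xi_k}p_k(\xi)\cos(4\pi\,\xi\cdot x),\qquad
\theta_p=\sum_{k=1}^\infty\theta_{p,k}.
\]

We first estimate derivatives. Put $\tau=(\log2)/(2\alpha)$. From $(\tau L_k)^s/s!\le e^{\tau L_k}$ we get $L_k^{\alpha s}\le\tau^{-\alpha s}s!^\alpha2^{L_k/2}$. So each partial derivative of $\theta_{p,k}$ of order $s\ge0$ is bounded by
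\[
L_k^{\alpha n}\,2^{-L_k}(4\pi L_k^\alpha)^s\le L_k^{\alpha n}\,2^{-L_k/2}(4\pi\tau^{-\alpha})^s\,s!^\alpha .
\]
Since $\sum_{L\ge1}L^{\alpha n}2^{-L/2}<\infty$, the function $\theta_p$ is of class $\alpha$, with bounds independent of $p$ and of the sequence $(L_k)$. Hence there is $\varepsilon>0$, also independent of these, such that $\varepsilon\chi\theta_p$ is $\frac12$-Lipschitz. The map
\[
f_p(x)=x+\varepsilon\chi(x)\theta_p(x)e_1
\]
then belongs to $\Gev^\alpha_c(\R^n)\cap\Gamma_{Q^\circ}$, and both $f_p$ and $f_p^{-1}$ are $2$-Lipschitz. Let $G_p$ be generated by $f_p$, $a$, $b$ and the $h_\omega$.

We now choose $(L_k)$ growing so fast that
\[
\varepsilon2^{L_1}\ge4,\qquad\sum_{i>j}L_i^{\alpha n}2^{-L_i}\le2^{-2L_j-2}\quad\text{for all }j .
\]
Suppose that $p$ and $p'$ first differ in the coordinate $j\le k$. The functions $\cos(4\pi\,\xi\cdot x)$, $\xi\in\Xi_j$, are orthogonal on $[1/4,3/4]^n$ and have mean square $1/2$. Some coefficient of $\theta_{p,j}-\theta_{p',j}$ has absolute value at least $2^{-2L_j}$. So there is $x\in[1/4,3/4]^n$ with
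\[
|\theta_{p,j}(x)-\theta_{p',j}(x)|\ge2^{-2L_j-1}.
\]
The earlier terms of $\theta_p-\theta_{p'}$ vanish, and the later ones contribute at most $2^{-2L_j-2}$. Hence
\[
|f_p(x)-f_{p'}(x)|\ge\varepsilon2^{-2L_j-2}\ge2^{-3L_k}.
\]
By Lemma \ref{lem:reconstruct}, the family is coded with lengths $\ell_k=154L_k$. Finally,
\[
\log|P_k|=L_km_k^n\log2\ge2^{-n}(\log2)\,L_k^{\alpha n+1}. \qedhere
\]
\end{proof}

\section{Main results and their corollaries}

We return to the notation of Section 4. A set $S$ of nonempty words is a point of $P=\prod_{k\ge1}P_k$, where $P_k$ is the set of all subsets of $\{0,1\}^k$. Let $\widetilde G_S$ be the group with generators $h_0,h_1,a,t,f$ and defining relations \eqref{eqn:relations}.

\begin{lem}\label{lem:final}
For almost every $S$, every $C^\infty$ action of $\widetilde G_S$ on a compact manifold sends $z$ to the identity.
\end{lem}
\begin{proof}
The words $W_v$ show that $(\widetilde G_S)$ is a coded family with marker $z$ and lengths $\ell_k=10k$. We have $\log|P_k|=2^k\log2\ge e^{\ell_k/20}$ for large $k$. So Proposition \ref{prop:count} (i) applies.
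\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $S$ be as in Lemma \ref{lem:final}. By Lemma \ref{lem:relations}, $G_S$ is a quotient of $\widetilde G_S$ in which $z\ne1$. Hence $G_S$ satisfies (ii). It satisfies (i) by Proposition \ref{prop:embed} and Lemma \ref{lem:radial}. It is torsion-free because it acts faithfully on $\R$ by increasing maps.

There are continuum many such sets $S$. By Lemma \ref{lem:relations}, the group $G_S$ together with its five generators determines $S$. A countable group has only countably many $5$-tuples of elements, so continuum many isomorphism classes occur.
\end{proof}

For Corollary \ref{cor:B} we use Thompson's group $T$, with its usual piecewise linear action on $\R/\Z$. The following facts are standard (\cite{CFP}). The group $T$ is finitely generated and simple. Every open arc supports two noncommuting elements of $T$. Any ordered pair of disjoint standard dyadic intervals is carried to any other such pair by an element of $T$ which is affine on both intervals. By a theorem of Ghys--Sergiescu, this action is topologically conjugate to an action by $C^\infty$ diffeomorphisms (\cite{GS}). The way in which we enlarge $G_S$ is similar to constructions in \cite{KKL} and \cite{KK}.

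\begin{proof}[Proof of Corollary \ref{cor:B}]
Regard $T$ as a subgroup of $\Diff^\infty(S^1)$. The words ``dyadic'' and ``affine'' refer to the topological coordinate in which its action is the usual one. Take pairwise disjoint standard dyadic intervals $A_0,\dots,A_6$. Take $c_j\in T$ mapping $A_0$ affinely onto $A_j$, with $c_0=\id$.

Let $S$ be as in Lemma \ref{lem:final}. By Proposition \ref{prop:embed} we may regard $G_S$ as a subgroup of $\Diff^r(S^1)$ supported in the interior of $A_0$. Denote its five generators by $g_1,\dots,g_5$, and put
\[
g_{i,j}=c_jg_ic_j^{-1},\qquad \hat g_i=g_{i,0}\,g_{i,i}^{-1},\qquad
\Gamma=\langle T,\hat g_1,\dots,\hat g_5\rangle\subset\Diff^r(S^1).
\]
The group $\Gamma$ is infinite and finitely generated.

We show that $\Gamma$ is simple. Let $\Delta$ be a nontrivial normal subgroup. Some element of $\Delta$ moves an open arc off itself. By Lemma \ref{lem:comm} (ii), $\Delta$ contains a nontrivial element of $T$, and so $T\subset\Delta$. Elements of $T$ carry the pair $(A_0,A_i)$ affinely to $(A_0,A_6)$ and to $(A_i,A_6)$. They conjugate $\hat g_i$ to
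\[
x=g_{i,0}\,g_{i,6}^{-1}\qquad\text{and}\qquad y=g_{i,i}\,g_{i,6}^{-1}
\]
respectively. Thus $\hat g_i$, $x$ and $y$ have the same image in $\Gamma/\Delta$. Since $\hat g_iy=x$, this image is trivial. Hence $\Delta=\Gamma$.

The elements $g_{1,1},\dots,g_{5,5}$ commute with each other and with $G_S$. So a word with exponent sum zero in each generator takes the same value on $(\hat g_i)$ as on $(g_i)$. This applies to $z$ and to all $W_v$. We obtain a homomorphism $\widetilde G_S\to\Gamma$ under which $z$ has nontrivial image. By Lemma \ref{lem:final}, every $C^\infty$ action of $\Gamma$ on a compact manifold has a nontrivial kernel. As $\Gamma$ is simple, the action is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Apply Proposition \ref{prop:count} (ii), with $\kappa=\alpha n$, to the family of Proposition \ref{prop:gevrey}. For almost every $p$, the nontrivial element $z\in G_p$ lies in the kernel of every homomorphism $G_p\to\Gev^\beta(N)$ with $\beta\dim N<\alpha n$.
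\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Put $n=\dim M$. An analytic chart embeds $\Gev^\alpha_c(\R^n)$ in $\Gev^\alpha(M)$. The image of the group of Theorem \ref{thm:C} has both properties.
\end{proof}

\noindent
{\bf Remark.} In the proof of Proposition \ref{prop:count} (i), the order of differentiability $s$ is chosen after the Lipschitz constant $\Lambda$. This is why the method does not exclude actions of a fixed finite regularity. Proposition \ref{prop:embed} shows that the limitation is real: the groups $G_S$ gain derivatives at the cost of a larger dilation $\mu$. In the Gevrey estimate $\Lambda$ affects only a constant factor, which is why the exponent can be determined exactly.

\end{document}
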